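\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.85in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\CAT}{\operatorname{CAT}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title{Products of Locally Nilpotent Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We show that the Kegel--Wielandt theorem fails for locally finite groups. For any primes $p$ and $q$, every countable locally finite group embeds in a simple locally finite group $G=AB$, where $A$ is a metabelian group of exponent $p^2$, $B$ is a $q$-group, and $A\cap B=1$. When $p\ne q$, Hall's universal group has such a factorization.
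\end{abstract}

\maketitle
\section{Introduction}

By the Kegel--Wielandt theorem, a finite group $G=AB$ with nilpotent subgroups $A$ and $B$ is soluble; see \cite[Theorem~2.4.3]{AFG}. Weaker hypotheses on the factors still restrict the nonsoluble part of $G$. Kazarin \cite{Kazarin} listed the composition factors that can occur when the factors are soluble, and Khukhro and Shumyatsky \cite{KS} bounded the nonsoluble length in terms of the generalized Fitting heights of factors of coprime orders. For supersoluble factors, Li and Yang \cite{LY} showed that the nonsoluble length is at most one and that only the groups $\PSL_2(p)$, with $p$ prime, appear as nonabelian composition factors.

A problem going back to Kegel's paper \cite{Kegel} of 1965 is whether this theory extends to locally finite groups: \emph{is a locally finite product of two locally nilpotent subgroups locally soluble?} Kegel obtained a positive answer for linear groups and for factors with finite conjugacy classes. Kazarin did so when one factor is abelian, and Franciosi, de Giovanni, and Sysak obtained a further positive result for hypercentral factors; see \cite{FGS} and the references therein. In the other direction, Suchkov and Sushchanski\u{\i} constructed products of two locally finite groups that are not periodic (see \cite[Chap.~3]{AFG}), and Sysak \cite{Sysak} constructed locally soluble products of two $p$-groups that are not $p$-groups. These examples do not decide the problem, which, as far as we know, has remained open. We answer it in the negative.

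For a prime $p$, let $W_p=C_p\wr E$ be the restricted wreath product of a group of order $p$ by a countably infinite elementary abelian $p$-group $E$. Thus $W_p$ is a metabelian locally finite group of exponent $p^2$.

\begin{theorem}\label{thm:main}
Let $p$ and $q$ be primes, not necessarily distinct. Every countable locally finite group embeds in a countable simple locally finite group
\[
G=AB,\qquad A\cap B=1,
\]
where $A\cong W_p$ and $B$ is a residually finite $q$-group. The group $G$ is the union of an ascending chain of finite alternating groups.
\end{theorem}

Both factors are locally nilpotent, and hence locally supersoluble, whereas $G$ contains every finite group. So neither Burnside's $p^aq^b$ theorem nor any of the results in the first paragraph has a local version. Taking $p=q$, we obtain an infinite simple locally finite group that is a product of two $p$-subgroups.

\emph{Hall's universal group} is the unique countable locally finite group in which every finite group embeds and any two isomorphic finite subgroups are conjugate \cite{Hall}. It is simple and contains every countable locally finite group. For distinct primes, this single group can be factorized.

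\begin{theorem}\label{thm:hall}
Let $U$ be Hall's universal group, and let $p$ and $q$ be distinct primes. Then $U=AB$, where $A\cong W_p$ and $B$ is a residually finite $q$-group.
\end{theorem}

There is also a statement about finite groups. Sysak strengthened It\^o's theorem by showing that every subgroup contained in the set $AB$ is metabelian when $A$ and $B$ are abelian; see \cite[Lemma~2.4]{AS}. The Kegel--Wielandt theorem admits no such strengthening.

\begin{corollary}\label{cor:finite}
Let $H$ be a finite group, and let $p$ and $q$ be primes. Then $H$ embeds in a finite alternating group having a metabelian subgroup $P$ of exponent dividing $p^2$ and a $q$-subgroup $Q$ such that $H\subseteq PQ$.
\end{corollary}

\begin{proof}
Embed $H$ in a group $G=AB$ as in Theorem~\ref{thm:main}, and write each $h\in H$ as $a_hb_h$ with $a_h\in A$ and $b_h\in B$. The subgroups $P=\langle a_h:h\in H\rangle$ and $Q=\langle b_h:h\in H\rangle$ are finite, so both lie in one of the alternating groups whose union is $G$.
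\end{proof}

By Kazarin's result on abelian factors, the metabelian factor in Theorems~\ref{thm:main} and~\ref{thm:hall} cannot be replaced by an abelian one. We do not know whether both factors can be taken soluble.

The groups are built by factorizing one element at a time. Section~\ref{sec:factors} enlarges a finite $p$-group $A$ and a finite $q$-group $B$ by elements $\alpha$ and $\beta$ that satisfy no short relations with them. In Section~\ref{sec:element} we impose the relation $g=\alpha\beta$, where $g$ is a given element of a finite group containing $A$ and $B$. The resulting group acts on a negatively curved square complex, and theorems of Agol \cite{Agol} and of Minasyan and Zalesskii \cite{MZ} allow us to return to a finite group. This step is modelled on Wise's theorem \cite{Wise} that negatively curved polygons of finite groups with at least four sides are residually finite. Section~\ref{sec:proofs} iterates the construction and proves Theorems~\ref{thm:main} and~\ref{thm:hall}.

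\section{Enlarging the factors}\label{sec:factors}

Graphs may have loops and multiple edges. A loop is a cycle of length $1$, two parallel edges form a cycle of length $2$, and the \emph{girth} of a graph is the least length of a cycle. We write $L/K$ for the set of left cosets of a subgroup $K$ of $L$.

For $x\in L$, let $\Lambda(L,K,x)$ be the graph with vertex set $L/K$ and edge set $L$, in which the edge $y$ joins $yK$ to $yxK$. The group $L$ acts on this graph and is transitive on its vertices. The edge paths of length $m$ starting at $K$ correspond to the words
\begin{equation}\label{eq:word}
w=k_1x^{\varepsilon_1}k_2x^{\varepsilon_2}\cdots k_mx^{\varepsilon_m},
\qquad k_i\in K,\quad \varepsilon_i=\pm1.
\end{equation}
The path of $w$ ends at $wK$. If $w_i=k_1x^{\varepsilon_1}\cdots x^{\varepsilon_{i-1}}k_i$, then its $i$th edge is $w_i$ when $\varepsilon_i=1$ and $w_ix^{-1}$ when $\varepsilon_i=-1$. We call $w$ \emph{reduced} if there is no $i$ with $k_{i+1}=1$ and $\varepsilon_{i+1}=-\varepsilon_i$. This says exactly that the path does not backtrack.

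We say that $x$ is \emph{$n$-free over $K$} if no reduced word \eqref{eq:word} with $1\le m\le n$ has its value in $K$. In that case $\Lambda(L,K,x)$ has girth at least $n+1$.

\begin{lemma}\label{lem:A}
For every finite subgroup $K$ of $W_p$, some element $\alpha\in W_p$ is $3$-free over $K$.
\end{lemma}

\begin{proof}
Write $W_p=\mathbb F_p[E]\rtimes E$, with multiplication $(u,e)(u',e')=(u+eu',ee')$. Choose a finite subgroup $E_0$ of $E$ such that $K\le\mathbb F_p[E_0]\rtimes E_0$. Choose $t\in E\setminus E_0$, set $E_1=\langle E_0,t\rangle$, and choose $s\in E\setminus E_1$. Regard $s$ as an element of $\mathbb F_p[E]$, and let
\[
\alpha=(s,t),\qquad\text{so that}\qquad \alpha^{-1}=(-t^{-1}s,t^{-1}).
\]

Suppose that a reduced word $w$ of the form \eqref{eq:word}, with $x=\alpha$ and $1\le m\le3$, has its value in $K$. Its projection to $E$ defines a closed path in $\Lambda(E_1,E_0,t)$. Let $y_1,\ldots,y_m\in E_1$ be the edges of this path. The first coordinate of $w$ lies in $\mathbb F_p[E_1]\oplus\mathbb F_p[E_1]s$, and its component in the second summand is
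\[
(\varepsilon_1y_1+\cdots+\varepsilon_my_m)s.
\]
This component vanishes because $w\in K$. Hence no edge occurs exactly once among $y_1,\ldots,y_m$. Since $m\le3$, all the $y_i$ are equal. The graph $\Lambda(E_1,E_0,t)$ has no loops, as $t\notin E_0$. Therefore $m=2$, and the path runs along one edge and back.

It follows that $\varepsilon_2=-\varepsilon_1$ and that $k_2=(u,1)$ for some $u\in\mathbb F_p[E_0]$. Since $w$ is reduced, $u\ne0$. But then
\[
k_1^{-1}w=\alpha^{\varepsilon_1}k_2\alpha^{-\varepsilon_1}=(t^{\varepsilon_1}u,1)
\]
does not lie in $\mathbb F_p[E_0]\rtimes E_0$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:B}
Every finite $q$-group $K$ is a retract of a finite $q$-group $L$ containing an element $\beta$ that is $4$-free over $K$.
\end{lemma}

\begin{proof}
Let $P=K*\langle x\rangle$, where $x$ has infinite order, and let $F$ be the kernel of the retraction $P\to K$ that sends $x$ to $1$. Then $F$ is freely generated by the $|K|$ conjugates of $x$ under $K$. Define
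\[
F_0=F,\qquad F_{j+1}=F_j^{\,q}[F_j,F_j].
\]
Each $F_j$ is a normal subgroup of $P$ whose index is a power of $q$. Free groups are residually finite $q$-groups, so $\bigcap_jF_j=1$.

By the normal form for free products, no reduced word \eqref{eq:word} with $m\ge1$ lies in $K$. Thus the finitely many elements $wk^{-1}$, where $k\in K$ and $w$ is reduced with $1\le m\le4$, are nontrivial. Choose $j$ such that $F_j$ contains none of them, and take $L=P/F_j$ and $\beta=xF_j$.
\end{proof}

\section{Factorizing one element}\label{sec:element}

\subsection{Complexes of groups and finite quotients}

We need two results from geometric group theory. The first is the two-dimensional case of the developability theorem for complexes of groups, which has its origin in work of Gromov, Gersten, Stallings, and Haefliger. Our terminology is that of \cite[Chap.~III.$\mathcal C$]{BH}. An edge in the link of a vertex comes from a corner of a $2$-cell, and its length is the angle at that corner.

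\begin{lemma}\label{lem:developable}
Let $\mathcal G$ be a complex of groups over a finite connected $2$-complex whose $2$-cells are convex polygons in the hyperbolic plane, glued by isometries of their edges. Suppose that, in the local development at each vertex, every cycle in the link of that vertex has length at least $2\pi$. Then $\pi_1(\mathcal G)$ acts on a $\CAT(-1)$ complex $X$ with quotient complex of groups $\mathcal G$. In particular, the local groups embed in $\pi_1(\mathcal G)$, the cell stabilizers are their conjugates and fix the cells pointwise, and the vertex links of $X$ are those of the local developments.
\end{lemma}

\begin{proof}
See \cite[Chap.~III.$\mathcal C$, 4.17 and 4.18]{BH}.
\end{proof}

A group is \emph{conjugacy separable} if any two nonconjugate elements have nonconjugate images in some finite quotient. Such a group is residually finite.

\begin{lemma}\label{lem:separable}
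A word-hyperbolic group that acts properly and cocompactly on a $\CAT(0)$ cube complex is conjugacy separable.
\end{lemma}

\begin{proof}
The group is virtually compact special by \cite[Theorem~1.1]{Agol}, and virtually compact special hyperbolic groups are conjugacy separable by \cite[Theorem~1.1]{MZ}.
\end{proof}

\subsection{The extension step}

For subgroups $A$ and $C$ of a group $G$, we say that $C$ \emph{avoids} $A$ in $G$ if $A\cap C^x=1$ for every $x\in G$. This holds automatically when $A$ and $C$ are finite of coprime orders.

\begin{proposition}\label{prop:step}
Let $G$ be a finite group with subgroups $A$ and $B$ such that $B$ avoids $A$, and let $g\in G\setminus AB$. Let $A^*\ge A$ and $B^*\ge B$ be finite groups. Suppose that $\alpha\in A^*$ is $3$-free over $A$ and that $\beta\in B^*$ is $4$-free over $B$. Then $G$, $A^*$, and $B^*$ embed in a finite group $G^*$, by maps that agree on $A$ and on $B$, in such a way that the following hold.
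\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $g=\alpha\beta$.
\item The subgroup $B^*$ avoids $A^*$ in $G^*$.
\item Every subgroup of $G$ that avoids $A$ in $G$ avoids $A^*$ in $G^*$.
\end{enumerate}
\end{proposition}

\begin{proof}
Set
\[
\Pi=A^**_AG*_BB^*,
\qquad
\Gamma=\Pi/\langle\!\langle\alpha\beta g^{-1}\rangle\!\rangle.
\]
We obtain $G^*$ as a quotient of $\Gamma$.

(1) We first describe $\Gamma$ as the fundamental group of a complex of groups. The group $\Pi$ is the fundamental group of a graph of groups with three vertices $a,v,b$, carrying $A^*,G,B^*$, and two edges $[v,a]$ and $[v,b]$, carrying $A$ and $B$. Use the same letters for the vertices of the Bass--Serre tree whose stabilizers are $A^*,G,B^*$. In this tree, the path
\begin{equation}\label{eq:path}
v,\quad a,\quad \alpha v,\quad \alpha b,\quad \alpha\beta v
\end{equation}
joins $v$ to its image under $\alpha\beta g^{-1}$. Attach to the graph of groups one quadrilateral, with trivial local group, along the corresponding loop. Thus its boundary runs through $v,a,v,b,v$, and its successive corners at $a,v,b,v$ carry the twisting elements $\alpha,1,\beta,g^{-1}$. There is no compatibility condition on these elements, because the complex has dimension $2$ and the group of the $2$-cell is trivial. We obtain a complex of groups $\mathcal G$ with $\pi_1(\mathcal G)=\Gamma$.

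In the link at a vertex of a local development, each corner contributes one regular orbit of edges. These edges can be read from \eqref{eq:path}, whose last edge is identified with $g[b,v]$. The links at $a$ and $b$ are
\[
\Lambda(A^*,A,\alpha)\qquad\text{and}\qquad\Lambda(B^*,B,\beta).
\]
By hypothesis, their girths are at least $4$ and $5$, respectively. The link at $v$ has vertex set $G/A\sqcup G/B$ and, for each $x\in G$, the two edges
\[
\{xA,\,xB\},\qquad \{xA,\,xgB\}.
\]
No two edges of the first kind are parallel, since $A\cap B=1$. No two of the second kind are parallel, since $A\cap gBg^{-1}=1$. If $xA=yA$ and $xB=ygB$, then $y^{-1}x\in A\cap gB$, contrary to $g\notin AB$. So the link at $v$ is a bipartite graph without multiple edges, and its girth is at least $4$.

(2) We next show that $\Gamma$ is conjugacy separable. Since
\[
\frac\pi2+\frac\pi4+\frac\pi5<\pi,
\]
there is a hyperbolic triangle with vertices $v,a,b$ and respective angles $\pi/2,\pi/4,\pi/5$. Doubling it along the side $ab$ gives a convex quadrilateral with right angles at $a$ and at the two copies of $v$, and with angle $2\pi/5$ at $b$. Its two sides at $a$ have equal length, as do its two sides at $b$. We may therefore give the $2$-cell of $\mathcal G$ this shape. By (1), every cycle in the link at $a$ or $v$ has length at least $4\cdot\pi/2=2\pi$, and every cycle in the link at $b$ has length at least $5\cdot2\pi/5=2\pi$.

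By Lemma~\ref{lem:developable}, the groups $G$, $A^*$, and $B^*$ embed in $\Gamma$, and $\Gamma$ acts on a $\CAT(-1)$ complex $X$ with quotient $\mathcal G$. The local groups are finite, so $X$ is locally finite and the action is proper and cocompact. Hence $\Gamma$ is word-hyperbolic. Now replace every quadrilateral of $X$ by a Euclidean unit square. As $X$ is simply connected and all its links have girth at least $4$, Gromov's link condition \cite[Chap.~II.5]{BH} shows that the result is a $\CAT(0)$ cube complex. By Lemma~\ref{lem:separable}, $\Gamma$ is conjugacy separable.

(3) We verify the analogues of (ii) and (iii) in $\Gamma$. Continue to write $a,v,b$ for the vertices of $X$ with stabilizers $A^*,G,B^*$. Call the translates of $[v,a]$ and $[v,b]$ the $A$-edges and the $B$-edges of $X$, respectively.

Let $1\ne c\in A^*$, and let $Y$ be the set of fixed points of $c$ in $X$. It is a subcomplex containing $a$, and it is connected because geodesics in $X$ are unique. The $2$-cells have trivial stabilizers, so $Y$ is a graph. An $A$-edge and a $B$-edge can meet only at a translate of $v$. Their common stabilizer is then conjugate to $A\cap B^x$ for some $x\in G$, and so is trivial. Hence no $A$-edge of $Y$ meets a $B$-edge of $Y$. Since $Y$ is connected and all edges at $a$ are $A$-edges, $Y$ contains no $B$-edge.

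It follows that $Y$ contains no translate of $b$. Thus $c$ lies in no conjugate of $B^*$, and $B^*$ avoids $A^*$ in $\Gamma$.

Now let $C\le G$ avoid $A$ in $G$, and suppose that $\gamma^{-1}c\gamma\in C$ for some $\gamma\in\Gamma$. Then $\gamma v\in Y$. Since $Y$ is connected and also contains $a$, it contains an $A$-edge at $\gamma v$. So $\gamma^{-1}c\gamma$ fixes an $A$-edge at $v$ and therefore lies in a $G$-conjugate of $A$. This contradicts the choice of $C$. Hence $C$ avoids $A^*$ in $\Gamma$.

(4) The subset $G\cup A^*\cup B^*$ of $\Gamma$ is finite. By (2), there is a finite quotient $G^*$ of $\Gamma$ in which any two elements of this subset that are not conjugate in $\Gamma$ remain nonconjugate. Taking one of the two elements to be $1$, we see that $G$, $A^*$, and $B^*$ embed in $G^*$. Assertion (i) holds by the definition of $\Gamma$, and (ii) and (iii) follow from (3).
\end{proof}

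\section{Proofs of the main theorems}\label{sec:proofs}

To make the limit simple and to embed a prescribed group in it, we pass to an alternating group after each extension step.

\begin{lemma}\label{lem:alternating}
Let $G$ be a finite group with subgroups $A$, $B$, and $C$ such that $B$ and $C$ avoid $A$. Let $C^*\ge C$ be a finite group. Then $G$ and $C^*$ embed in a finite alternating group of degree at least $5$, by maps that agree on $C$, in such a way that $B$ and $C^*$ avoid $A$ in this alternating group.
\end{lemma}

\begin{proof}
Let $G$ act on the disjoint union $\Delta$ of $2|C^*|$ copies of the set $G/A\sqcup G$. This action is faithful, and $A$ fixes a point. Since $B$ and $C$ avoid $A$, both act semiregularly. The number of $C$-orbits is divisible by $|C^*:C|$, so the action of $C$ extends to a semiregular action of $C^*$ on $\Delta$.

Let $\Omega$ be the disjoint union of two copies of $\Delta$. Then $|\Omega|\ge8$, and $G$ and $C^*$ act faithfully on $\Omega$ by even permutations. Every element of $A$ has a fixed point, whereas no nontrivial element of $B$ or $C^*$ has one. Hence $B$ and $C^*$ avoid $A$ in $\Alt(\Omega)$.
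\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $H$ be a countable locally finite group, written as the union of a chain of finite subgroups $1=H_0\le H_1\le\cdots$. Let $W_p=\{z_0,z_1,\ldots\}$. We construct a chain of finite alternating groups
\[
G_0\le G_1\le\cdots
\]
of degree at least $5$, together with ascending chains of subgroups $A_n,B_n,H_n\le G_n$, satisfying the following conditions.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The group $A_n$ is identified with a finite subgroup of $W_p$ containing $z_0,\ldots,z_{n-1}$, and these identifications respect the inclusions.
\item The group $B_n$ is a $q$-group, and $B_{n-1}$ is a retract of $B_n$ if $n\ge1$.
\item The subgroups $B_n$ and $H_n$ avoid $A_n$ in $G_n$.
\end{enumerate}
As we proceed, we list the elements of $G_0$, then those of $G_1\setminus G_0$, and so on. We also require the following.
\begin{enumerate}[label=\textup{(\alph*)},start=4]
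\item The first $n$ elements of the list lie in $A_nB_n$.
\end{enumerate}

Begin with $G_0=\Alt(5)$ and $A_0=B_0=1$. Suppose that the $n$th stage has been constructed. Since $G_n$ is nonsoluble, Burnside's $p^aq^b$ theorem gives $G_n\ne A_nB_n$. Let $g$ be the first element of $G_n$ in the list that is not in $A_nB_n$.

By Lemma~\ref{lem:A}, there is an element $\alpha\in W_p$ that is $3$-free over $A_n$. Set
\[
A_{n+1}=\langle A_n,\alpha,z_n\rangle\le W_p.
\]
This group is finite. By Lemma~\ref{lem:B}, $B_n$ is a retract of a finite $q$-group $B_{n+1}$ containing an element $\beta$ that is $4$-free over $B_n$. Proposition~\ref{prop:step} gives a finite group $G_n^*$ containing $G_n$, $A_{n+1}$, and $B_{n+1}$, in which $g=\alpha\beta$ and both $B_{n+1}$ and $H_n$ avoid $A_{n+1}$. Apply Lemma~\ref{lem:alternating} to $G_n^*$, its subgroups $A_{n+1},B_{n+1},H_n$, and the overgroup $H_{n+1}$ of $H_n$. Let $G_{n+1}$ be the resulting alternating group. Then (a)--(c) hold for $n+1$. So does (d), because the $(n+1)$st element of the list either lies in $A_nB_n$ or equals $g$.

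Now let
\[
G=\bigcup_nG_n,\qquad A=\bigcup_nA_n,\qquad B=\bigcup_nB_n.
\]
As the union of an ascending sequence of finite simple groups, $G$ is countable, locally finite, and simple. It contains $H$. Conditions (a), (c), and (d) give $A\cong W_p$, $A\cap B=1$, and $G=AB$, respectively. By (b), $B$ is a $q$-group, and composing the retractions $B_{m+1}\to B_m$ for $m\ge n$ defines a retraction of $B$ onto $B_n$. Hence $B$ is residually finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hall}]
Repeat the preceding construction with $H=1$, but replace the use of Lemma~\ref{lem:alternating} by the regular embedding
\[
G_n^*\le G_{n+1}=\Sym(G_n^*),
\]
as in \cite{Hall}. Since $p\ne q$, condition (c) holds automatically. The union is again a countable locally finite group $G=AB$, where $A\cong W_p$ and $B$ is a residually finite $q$-group.

The group $G$ contains symmetric groups of unbounded degree, and hence every finite group. Let $K$ and $L$ be isomorphic finite subgroups of $G$, and choose $n$ with $K,L\le G_n^*$. Both act semiregularly on the set $G_n^*$, with the same number of orbits. They are therefore conjugate in $G_{n+1}$. Thus $G$ has the properties that characterize $U$, and $G\cong U$.
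\end{proof}

\end{document}
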